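# Anomalous dissipation for the unforced three-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct fixed initial data in $H^\sigma(\mathbb T^3)$, $\sigma>0$, for which Leray–Hopf solutions of the Navier–Stokes equations, with no force and no boundary, exhibit anomalous dissipation along a set of viscosities tending to zero. The dissipated fraction of the energy can be arbitrarily close to one. With smooth data converging strongly in $H^\sigma$, the anomaly holds in the full limit $\nu\to0$. The inviscid limits are dissipative weak solutions of the unforced Euler equations.

## 1. Introduction

Consider
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0\qquad\text{on }\mathbb T^3=\mathbb R^3/\mathbb Z^3 .\tag{1.1}$$
The zeroth law of turbulence asserts that turbulent solutions satisfy
$$\liminf_{\nu\to0}\ \nu\int_0^T\|\nabla u^\nu\|_2^2\,dt>0.\tag{1.2}$$
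Data or forces oscillating at length $\sqrt\nu$ give (1.2) for purely linear reasons. Bruè and De Lellis [BDL] therefore pose the problem with uniformly regular forces and $L^2$-precompact data, and note that no example is known. To my knowledge this has remained so.

### Previous results

*Passive scalars.* After the first deterministic example [DEIJ], Armstrong and Vicol [AV] constructed a Hölder field that anomalously dissipates every mean-zero $H^1$ scalar. Later work obtained optimal scalar regularity [BSW2], total dissipation [HR], and the sharp modulus of continuity [LLT]. In [BSW1] the field is a weak Euler solution built by convex integration. None of these fields is known to be a limit of unforced Leray–Hopf solutions.

*Forced Navier–Stokes.* In [BDL], (1.2) is proved along a sequence of viscosities, with viscosity-dependent forces bounded in $C_tC^\alpha_x$ for all $\alpha<1$. See [BCCDS, CP, Li] for further developments. In these constructions a rough force drives the cascade.

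*Unforced Navier–Stokes.* Jeong and Yoneda [JY] proved enhanced dissipation, with lower bounds that vanish as $\nu\to0$.

### The new result

As in [JY, BDL], we use solutions $u=(v,\theta)$ that are independent of $x_3$. Then $v$ solves the two-dimensional Navier–Stokes equations, and both $\theta$ and $\omega=\operatorname{curl}v$ solve
$$\partial_tF+v\cdot\nabla F=\nu\Delta F.\tag{1.3}$$
For $L^2$ data these solutions are global, smooth for $t>0$, and satisfy the energy equality. They are also unique among three-dimensional Leray–Hopf solutions, by the argument of [BLNNT]; we do not use this.

Let $S=\operatorname{diag}(-1,1)$, and let $B_a$ be the disc of radius $a$ about $0$.

**Theorem 1.** *There is $\sigma>0$ with the following property. Let $0<R\le1/20$, and let $\bar v$ be a smooth divergence-free field on $\mathbb T^2$ equal to $Sx$ on $B_{5R}$. Then there are a divergence-free $v_0\in H^\sigma(\mathbb T^2)$, as close to $\bar v$ in $H^\sigma$ as we wish, and a set $\mathcal V$ of viscosities, of asymptotic density one in the variable $\log\log(1/\nu)$, such that the following holds. For $\theta_0\in C^\infty(\mathbb T^2)$, let $u^\nu$ solve (1.1) with the fixed datum $u_0=(v_0,\theta_0)$.*

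**(a)** *If $\theta_0$ is not constant on the arc $\mathcal C=\{|x|=R,\ \pi/12<\arg x<\pi/6\}$, then for every $T>0$,*
$$\liminf_{\mathcal V\ni\nu\to0}\ \nu\int_0^T\|\nabla u^\nu\|_2^2\,dt>0 .$$

**(b)** *For every $T,\varepsilon>0$ there is $\theta_0$ such that*
$$\limsup_{\mathcal V\ni\nu\to0}\|u^\nu(T)\|_2^2\le\varepsilon\|u_0\|_2^2 .$$

**(c)** *There are smooth divergence-free $v_0^\nu\to v_0$ in $H^\sigma$ such that, for the smooth solutions with data $(v_0^\nu,\theta_0)$, (a) and (b) hold in the full limit $\nu\to0$.*

**(d)** *There is $T_0>0$ such that, in the setting of (a), every sequence $\mathcal V\ni\nu\to0$ has a subsequence along which $u^\nu$ converges in $C([0,T_0];L^2_{\rm weak})$ to a weak solution $u$ of the unforced Euler equations. It satisfies $\|u(t)\|_2<\|u_0\|_2$ for all $t\in(0,T_0]$.*

The data in (a) are $L^2$-dense among divergence-free data independent of $x_3$. Indeed, by cutting off stream functions, any smooth field can be changed to $Sx$ on a small disc at small cost in $L^2$.

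Our data are unbounded, and $\sigma$ is small. Some roughness is necessary for dissipation on every interval $[0,T]$, by weak–strong stability. We make no claim about a fixed smooth datum, about generic data, or about the fixed datum when $\nu\notin\mathcal V$.

### The mechanism

Two vortices at distance $2d$, with almost opposite circulations of size $\Gamma$, travel around a large circle at speed about $\Gamma/d$. The motion is so fast that the pair feels only the circular average of the ambient flow. By the mean value property, concentric circles of this kind stay concentric and keep their radii, while a background strain carries fluid through them.

A passing pair displaces fluid permanently. This is Darwin's drift [Da], whose role in stirring is studied in [TC]. A thin band of $M$ circles with $\Gamma=s/M$ applies a strong shear when $s$ is large. Its energy is only $s^2/M$, up to a logarithm. The strain rotates the fluid between successive bands, so the shears compose hyperbolically. This drives $\theta$ to scales far below the vortex cores, where it is destroyed by a viscosity too small to harm the vortices.

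Several tools are borrowed. We control the cores by an energy deficit and a stream function used as a modified radius, following Meyer [Me]; see also [MP, ISG, HQSZ]. Section 5 adapts classical cone and stable-direction arguments from hyperbolic dynamics. Alternating shears were used for anomalous dissipation in [DEIJ, EL]. The last step uses the fluctuation–dissipation identity of [DE].

## 2. The initial data

Write $x^\perp=(-x_2,x_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Put $N=\frac1{2\pi}\log|x|$ and $K=\nabla^\perp N$. Let $G$ be the mean-zero periodic Green function, $\Delta G=\delta-1$. Let $\mathsf m_a\ge0$ be a standard radial mollifier supported in $B_a$.

### Parameters

Let $A$ and $k_1$ be large integers, and let $k_{j+1}=2^{k_j}$. The parameters of *epoch* $j$, with $k=k_j$, are
$$\ell=k^{-3},\quad s=k^{32},\quad M=k^A,\quad L=M^A,\quad h=L^{-2},$$
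$$d=h^A,\quad r=d^A,\quad \Gamma=s/M,\quad g=h/M .$$
We add a subscript when the epoch is not clear.

A letter $C$ in an exponent denotes an absolute constant, independent of $A$. We fix $A$ so large that, for each of the finitely many such constants,
$$M^C\le L^{1/100},\qquad h^{-C}\le d^{-1/100},\qquad d^{-C}\le r^{-1/100}.$$
Unless stated otherwise, implicit constants depend only on $A,R,\bar v$. We then take $T_0\le1$ small, $k_1$ large, and finally $\nu$ small.

Define $J=J(\nu)$ by
$$r_{J+1}^4<\nu\le r_J^4 .$$
A quantity is *polynomially bounded* if it is $O(\nu^{-p})$ for some $p$. It is *negligible* if it is $O(\nu^p)$ for every $p$. In these two notions, constants may depend on anything except $\nu$.

### Vortices

Epoch $j$ consists of $k_j^2$ *stages*. Number all stages consecutively by $n\ge1$. Each stage inherits the parameters of its epoch. Set
$$R_n=R+\sum_{n'\ge n}\ell_{n'},$$
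so that $R_n-R_{n+1}=\ell_n$ and $R_1-R\le2/k_1$.

Stage $n$ contains $M$ vortex pairs. For $i=1,\dots,M$, put
$$R_{n,i}=R_n-ig,\qquad\Gamma_i=\frac{\Gamma}{1+iM^{-3}},\qquad\Gamma_\pm=\Gamma_i\Big(\pm1+\frac d{R_{n,i}}\Big),\qquad\gamma=\Gamma_++\Gamma_- .$$
Let $\mu_r$ be the uniform probability density on $B_r$. Let $\mu_\pm$ be the translate of $\mu_r*\mathsf m_{r^2}$ centered at $(R_{n,i}\mp d,0)$. The vorticity of the pair is
$$f=\Gamma_+\mu_++\Gamma_-\mu_- .$$

Fix a smooth probability density $\varpi$ on $\mathbb T^2$ that vanishes on $B_{5R}$. Define
$$v_0=\bar v+\sum_{\text{all pairs}}\nabla^\perp G*(f-\gamma\varpi),$$
and let $v_0^J$ be the same expression with only the epochs $j\le J$.

Since $\mu_\pm$ are probability densities bounded by $1/(\pi r^2)$,
$$\|\nabla G*f\|_2^2\lesssim\Gamma^2\log(1/r),\qquad\|\nabla^2G*f\|_2\lesssim1/r .$$
Outside the disc of radius $g/4$ about the pair, $|\nabla G*f|\lesssim dh^{-C}$. These discs are disjoint. Hence the sum $v_j$ of the fields $\nabla^\perp G*f$ over epoch $j$ satisfies
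$$\|v_j\|_2\lesssim\big(k^2M\Gamma^2\log(1/r)\big)^{1/2}+dh^{-C}\lesssim k^{-1},\qquad\|v_j\|_{H^1}\lesssim r^{-2}=k^{4A^4}.$$
With $\sigma=1/(10A^4)$, interpolation gives
$$\|v_j\|_{H^\sigma}\lesssim k_j^{-1/2}.\tag{2.1}$$
The sum of $\gamma$ over the epoch is $O(k^2sd)$. Therefore $v_0^J\to v_0$ in $H^\sigma$, and
$$\|v_0-\bar v\|_{H^\sigma}\lesssim k_1^{-1/2},\qquad\|v_0-v_0^J\|_2\lesssim k_{J+1}^{-1}.\tag{2.2}$$

## 3. The planar flow

In Sections 3–5, $v=v^\nu$ is a family of smooth solutions of the unforced two-dimensional Navier–Stokes equations such that
$$v(0)-v_0^{J(\nu)}\text{ is negligible in every }H^m.\tag{H}$$
In particular, $\|v(t)\|_2\lesssim1$.

**Lemma 2.** *On $[0,1]$, all $H^m$ norms of $v$ are polynomially bounded. The same holds for periodic solutions of (1.3) whose data are polynomially bounded in every $H^m$. For planar Navier–Stokes solutions with data merely bounded in $L^2$, the $H^m$ norm at time $t\le1$ is bounded by a constant times a power of $1/(\nu t)$.*

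*Proof.* The energy estimate for (1.3) gives
$$\frac d{dt}\|F\|_{H^m}^2+\nu\|\nabla F\|_{H^m}^2\lesssim_m\nu^{-1}\big(\|v\|_\infty^2\|F\|_{H^m}^2+\|v\|_{H^m}^2\|F\|_\infty^2\big).$$
Use the maximum principle and induct on $m$, first for $F=\omega$. The time integral of the right side is controlled by the estimate at level $m-1$.

For $L^2$ data, the energy equality gives a time before $t/4$ at which $\|\omega\|_2^2\lesssim1/(\nu t)$. Nash's estimate $\|F(t)\|_\infty\lesssim(\nu t)^{-1/2}\|F(0)\|_2$, valid for any divergence-free drift, then gives $\|\omega(t/2)\|_\infty\lesssim1/(\nu t)$. Repeat the induction, choosing a new starting time at each level from the preceding dissipation bound. ∎

Evolve each $\mu_\pm$ by (1.3) on $\mathbb R^2$, and keep the notation $f=\Gamma_+\mu_++\Gamma_-\mu_-$. The densities and their periodizations remain bounded by $1/(\pi r^2)$. Let $\omega_b$ be $\omega$ minus the periodizations of all the $f$. It solves (1.3), so $\|\omega_b\|_\infty\lesssim1$. Write
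$$v=v_b+\sum\nabla^\perp\psi_f,\qquad\psi_f=G*f .$$
Thus $v_b$ is $\nabla^\perp G*\omega_b$ plus the constant mean of $v$.

Let $W$ be $\sqrt{2\nu}$ times a planar Brownian motion. Define the area-preserving stochastic flow by
$$\Phi_t(a)=a+\int_0^tv(\Phi_{t'}(a),t')\,dt'+W(t).$$
Then $\mu_\pm(t)$ is the law of $\Phi_t(a)$ when $a$ has law $\mu_\pm(0)$.

Let $o(t)$ solve $o'=v(o,t)$, $o(0)=0$. For each pair, set
$$X_\pm=\int x\,\mu_\pm,\qquad z=\frac{X_++X_-}2,\qquad\rho=-\frac{R_{n,i}}{2d}(X_+-X_-),\qquad V_i=\frac{\Gamma_i}{4\pi d}.$$
The center of vorticity is
$$\bar z=\frac{\Gamma_+X_++\Gamma_-X_-}\gamma=z-\rho .$$
Initially $\bar z=0$ and $|\rho|=R_{n,i}$. Finally, define the negligible number
$$\epsilon_\nu=e^{-\nu^{-1/4}}+2\|\operatorname{curl}(v(0)-v_0^J)\|_1 .$$

**Proposition 3.** *On $[0,T_0]$, for every pair in the epochs $j\le J$,*
$$\mu_\pm\big(\{|x-X_\pm|\ge10r^{1/10}\}\big)\le\epsilon_\nu,\tag{3.1}$$
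$$|\bar z-o|+\big||\rho|-R_{n,i}\big|\le d^{1/2},\tag{3.2}$$
$$|o|\le R/10,\qquad\|\omega_b\|_{L^1(B_{3R})}\le\epsilon_\nu .\tag{3.3}$$
*Moreover, $\|v(t)\|_{H^\sigma}\lesssim1$, and*
$$(z-o)'=V_i\Big(\frac{(z-o)^\perp}{|z-o|}+O(d^{1/2})\Big).\tag{3.4}$$
*If two times differ by at most $d^{9/10}$, and so do the polar angles of $z-o$ at those times (modulo $2\pi$), then*
$$\text{the two values of }|z-o|\text{ differ by at most }d^{3/2}.\tag{3.5}$$

*Proof.* We assume (3.1)–(3.3) up to some time and strictly improve them. Continuity then extends them to $[0,T_0]$.

**Step 1: far fields and the background.** Since $v$ is polynomially bounded, so is each moment of $\mu_\pm$. Hence the tails in (3.1) contribute negligible amounts to all integrals below. By Lemma 2 and interpolation, the periodized densities are negligible in every $C^m$ outside the discs of radius $11r^{1/10}$. The same holds for $\omega_b$ on compact subsets of $B_{3R}$. Negligible terms are smaller than any fixed power of any $r_j$ with $j\le J$.

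It follows that
$$\Big|\int\varphi f\Big|\lesssim d\,\|\varphi\|_{C^1}.\tag{3.6}$$
For $x\in B_{3R}$ with $|x-X_\pm|\ge d/20$, and $0\le m\le4$,
$$\begin{aligned}\nabla^m\psi_f&=\nabla^m\sum_\pm\Gamma_\pm N(x-X_\pm)+O(\Gamma d),\\|\nabla^m\psi_f|&\lesssim\Gamma d\,(d+|x-z|)^{-m-1}.\end{aligned}\tag{3.7}$$
The proof of (2.1) also applies at the present time, and gives $\|v\|_{H^\sigma}\lesssim1$.

Every periodic solution of (1.3) satisfies
$$\Big|\frac d{dt}\int\varphi F\Big|\lesssim\|\varphi\|_{C^2}\|F\|_2.\tag{3.8}$$
Apply this to $\omega_b$, with $\varphi$ a derivative of the Biot–Savart kernel whose singularity has been cut off. We obtain
$$\|v_b(t)-Sx\|_{C^3(B_{5R/2})}\lesssim t+k_1^{-1}.\tag{3.9}$$
All pairs lie in $\{0.8R<|x|<1.2R\}$. Thus $\|v\|_{C^1(B_{R/2})}\lesssim1$, and $|v|\lesssim1$ on $\mathbb T^2\setminus B_{2R}$.

For small $T_0$ this gives $|o|\le R/20$. Also, a stochastic trajectory can pass from outside $B_{5R}$ into $B_{3R}$ only if $\sup|W|\gtrsim R$. That event has probability $O(e^{-c/\nu})$. This improves (3.3).

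**Step 2: the field seen by one pair.** Let $\psi$ be the stream function of $v$ on $\mathbb R^2$, with periodic part of mean zero. Put
$$\mathsf m=\mathsf m_{g/10},\qquad U=\mathsf m*v,\qquad\psi^e=\mathsf m*(\psi-N*f).$$
Then
$$v=K*f+\nabla^\perp\psi^e+(K-\mathsf m*K)*(\omega-f).\tag{3.10}$$
The kernel $K-\mathsf m*K$ is supported in $B_{g/10}$. By (3.2), no other vortex is within $g/2$ of $z$. So the last term in (3.10) is negligible within distance $g/4$ of $z$.

The energy bound and the equation bound $\partial_t\psi$ in $H^{-2}(\mathbb T^2)$. Together with (3.6), this gives
$$\|U\|_{C^4}+\|\partial_tU\|_{C^4}\lesssim h^{-C},\qquad\|\nabla^\perp\psi^e-U\|_{C^4}\lesssim dh^{-C}.\tag{3.11}$$
We also have $\|\partial_t\psi^e\|_{C^4}\lesssim d^{-C}$. To see this, differentiate $\mathsf m*N*f$ using (1.3), and insert (3.10). The interaction between the two vortices costs $O(1/d)$. The self-interactions are bounded using the oddness of $K$:
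$$\Big|\int\nabla\varphi\cdot(K*\mu)\,\mu\Big|\lesssim\|\nabla^2\varphi\|_\infty\|\mu\|_1^2 .\tag{3.12}$$

Let
$$I=\sum_\pm\int|x-X_\pm|^2\mu_\pm,$$
and write $\mathrm{Err}$ for $O(d^{-C}(r^2+I))$. In $X_\pm'=\int v\mu_\pm$, the self-interaction vanishes. Taylor expansion about the centers has no first-order term. Thus
$$X_\pm'=\Gamma_\mp K(X_\pm-X_\mp)+\nabla^\perp\psi^e(X_\pm)+\mathrm{Err}.\tag{3.13}$$

**Step 3: the energy deficit.** Define
$$\mathcal D_\pm=\iint\log|x-y|\,\big(\mu_\pm(x)\mu_\pm(y)-\mu_r(x)\mu_r(y)\big).$$
Initially $\mathcal D_\pm\lesssim r^2$, because $\|\mathsf m_{r^2}*\mathsf m_{r^2}*N-N\|_1\lesssim r^4$.

Among probability densities bounded by $1/(\pi r^2)$, the integral $\iint\mathbf 1_{|x-y|\le a}\,\mu(x)\mu(y)$ is maximized by $\mu_r$. Indeed, by the Riesz rearrangement inequality [LL, Theorem 3.7], it does not decrease under symmetric decreasing rearrangement. For a symmetric decreasing $\mu$, the function $\mathbf 1_{B_a}*\mu$ is symmetric decreasing, so each factor may in turn be replaced by $\mu_r$.

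Integrate this comparison against $da/a$, and retain only $2r\le a\le4r$. This gives
$$\mathcal D_\pm\ge(\log2)\,(\mu_\pm\otimes\mu_\pm)\{|x-y|>4r\}.\tag{3.14}$$
By (3.1), it follows that
$$I\lesssim r^2+r^{1/5}(\mathcal D_++\mathcal D_-).\tag{3.15}$$

Now compare
$$\mathcal E=\tfrac12\int(N*f)f+\int\psi^ef,\qquad\mathcal E_0=\Gamma_+\Gamma_-N(X_+-X_-)+\sum_\pm\Gamma_\pm\psi^e(X_\pm).$$
By (3.10), the transport contribution to $\mathcal E'$ is negligible. The viscous contribution is $O(\nu r^{-2})=O(r^2)$. Hence
$$\mathcal E'=\int(\partial_t\psi^e)f+\mathrm{Err}.$$
Up to its error, (3.13) is the Hamiltonian system $\Gamma_\pm X_\pm'=\nabla^\perp_{X_\pm}\mathcal E_0$. So
$$\mathcal E_0'=\sum_\pm\Gamma_\pm\partial_t\psi^e(X_\pm)+\mathrm{Err}.$$
Taylor expansion therefore yields
$$(\mathcal E-\mathcal E_0)'=\mathrm{Err},\qquad\mathcal E-\mathcal E_0=\frac1{4\pi}\sum_\pm\Gamma_\pm^2\mathcal D_\pm+\text{const}+\mathrm{Err}.$$
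Thus $\mathcal D_\pm\lesssim d^{-C}(r^2+\sup I)$, with the supremum over earlier times. Insert (3.15) and absorb, using $d^{-C}r^{1/5}\ll1$. We get
$$I+\mathcal D_\pm\lesssim d^{-C}r^2,\qquad\mu_\pm\{|x-X_\pm|>r^{1/2}\}\lesssim d^{-C}r^2.\tag{3.16}$$
The second bound follows from (3.14), since half the mass lies within $\sqrt{2I}$ of $X_\pm$.

**Step 4: confinement.** Consider $\mu=\mu_+$ and $X=X_+$; the other vortex is treated identically. Put $y=x-X$. Let $Q(y,t)$ be the function $\Gamma_-N(x-X_-)+\psi^e(x,t)$ minus its first-order Taylor polynomial at $X$. For $|y|\le10r^{1/10}$, equations (3.10), (3.13) and (3.16) give
$$v-X'=\Gamma_+K*\mu+\nabla^\perp Q+O(d^{-C}r^2),$$
$$|\partial_tQ|\lesssim d^{-C}|y|^2,\qquad|\nabla^mQ|\lesssim d^{-C}|y|^{2-m}\quad(m\le2).$$
Set $\Theta=\log|y|+2\pi Q/\Gamma_+$. The field $\Gamma_+K(y)+\nabla^\perp Q$ is tangent to the level sets of $\Theta$.

For $r^{1/3}\le a\le r^{1/10}$, put $\mu^{\rm out}=\mu\mathbf 1_{|y|>a/2}$. Taylor expansion and Chebyshev's inequality give
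$$K*\mu=K(y)+K*\mu^{\rm out}+O(I/a^3)\qquad(|y|\ge a).$$
On $a\le|y|\le10a$, let $\Lambda$ be a fixed smooth monotone function of $\Theta-\log a$, equal to $0$ below $1$ and to $1$ above $2$. Extend it by $0$ inside and by $1$ outside. Then $|\nabla^m\Lambda|\lesssim a^{-m}$ for $m\le2$. Since $r^2a^{-4}\le a^2$ and $\nu a^{-2}\le a^2$,
$$(\partial_t+v\cdot\nabla+\nu\Delta)\Lambda=\Gamma_+\nabla\Lambda\cdot(K*\mu^{\rm out})+O(d^{-C}a^2)\mathbf 1_{|y|\ge a}.\tag{3.17}$$

First take $a=r^{1/3}$. Integrate (3.17) against $\mu$, and use (3.12) and (3.16):
$$\frac d{dt}\int\Lambda\mu\lesssim d^{-C}(a^{-2}r^4+a^2r^2)\lesssim d^{-C}r^{8/3}.$$
So the mass outside radius $10r^{1/3}$ is $O(d^{-C}r^{8/3})$.

Next take $a=r^{1/10}$. Now
$$\|K*\mu^{\rm out}\|_\infty\lesssim\|\mu^{\rm out}\|_1^{1/2}\|\mu\|_\infty^{1/2}\lesssim d^{-C}r^{1/3}.$$
Hence the right side of (3.17) has absolute value at most $1/2$ everywhere.

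Along a stochastic trajectory starting in $\operatorname{supp}\mu(0)$, the function $\Lambda$ starts at $0$. By Itô's formula, it can reach $1$ only if a martingale with quadratic variation $O(\nu/a^2)$ reaches $1/2$. This has probability at most $e^{-ca^2/\nu}\le e^{-\nu^{-1/2}}$. We have improved (3.1).

**Step 5: averaging.** By (3.11), (3.13) and (3.16),
$$\begin{aligned}\bar z'&=U(\bar z+\rho)-\nabla U(\bar z+\rho)\rho+O(dh^{-C}),\\\rho'&=\Omega\rho^\perp+\nabla U(\bar z+\rho)\rho+O(dh^{-C}),\qquad\Omega=V_iR_{n,i}|\rho|^{-2}.\end{aligned}\tag{3.18}$$
Let $q=(\bar z-o,\ |\rho|-R_{n,i})$. Since $U(o)-v(o)$ is negligible, $q'=\mathcal F+O(dh^{-C})$, where
$$\mathcal F=\Big(U(\bar z+\rho)-\nabla U(\bar z+\rho)\rho-U(o),\ \ \frac{\rho\cdot\nabla U(\bar z+\rho)\rho}{|\rho|}\Big).$$
Let $\overline{\mathcal F}$ be the average of $\mathcal F$ over rotations of $\rho$. Its second component vanishes, because $U$ has zero flux through every circle.

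On the disc with center $\bar z$ and radius $|\rho|$,
$$\Delta U=\nabla^\perp\mathsf m*\omega=O(dh^{-C}).$$
Indeed, earlier epochs and the background are negligible there, and (3.6) applies to the present and later epochs. The mean value formula shows that the first component of $\overline{\mathcal F}$ is $U(\bar z)-U(o)+O(dh^{-C})$. By Step 1, $|\overline{\mathcal F}|\lesssim|q|+dh^{-C}$.

Let $\widetilde{\mathcal F}$ be the zero-average solution of $\rho^\perp\cdot\nabla_\rho\widetilde{\mathcal F}=\mathcal F-\overline{\mathcal F}$. As a function of $(\bar z,\rho,t)$, the corrector $\widetilde{\mathcal F}/\Omega$ has $C^1$ norm $O(dh^{-C})$. By (3.18), $\tilde q=q-\widetilde{\mathcal F}/\Omega$ satisfies
$$|\tilde q'|\lesssim|\tilde q|+dh^{-C}.$$
Since $q(0)=0$, Gronwall's inequality gives $|q|+|\tilde q'|\le d^{9/10}$. This improves (3.2) and closes the continuity argument. Equation (3.4) follows from (3.18).

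For (3.5), note that $\rho$ and $|z-o|$ are smooth functions of $q$ and of the polar angle of $z-o$. The angular derivative of $|z-o|$ is $O(|q|)$. Since $|q'|\lesssim h^{-C}$, the variables $(\bar z,\rho,t)$ differ by $O(d^{4/5})$ between the two times. Therefore $q=\tilde q+\widetilde{\mathcal F}/\Omega$ differs by $O(d^{17/10})$, and so does $|z-o|$. ∎

## 4. One stage acts as a strong shear

Fix a smooth even cutoff $\chi:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$.

### 4.1. The drift of one pair

Let $e_1,e_2$ be the standard basis, and set
$$\phi(\xi)=\log\frac{|\xi+e_2|^2}{|\xi-e_2|^2},\qquad P=-\nabla^\perp\big(\chi(|\xi|/L)\phi\big).$$
This is the truncated field of a vortex pair moving with velocity $e_1$. In the frame of the pair, particles solve
$$\frac{d\xi}{d\tau}=P(\xi)-e_1=\nabla^\perp H,\qquad H=\xi_2-\chi(|\xi|/L)\phi .$$

**Lemma 4.** *For large $L$ and $\eta\ne0$, the orbit arriving along $\xi_2=\eta$ stays at distance at least $1/2$ from $\pm e_2$. It leaves along the same line, delayed by a time $D(\eta)$. The function $D$ is smooth away from $0$. With absolute constants,*
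$$\int\langle\xi(\tau)\rangle^{-m}d\tau\lesssim\langle\eta\rangle^{1-m}+\log_+\frac1{|\eta|}\qquad(m=2,3),\tag{4.1}$$
$$D''(\eta)\ge c\,\eta^{-2}-C\langle\eta\rangle^{-2}.\tag{4.2}$$

*Proof.* Since $H$ is odd in $\xi_2$, we may take $\eta>0$. The orbit stays in the upper half-plane. On $|\xi-e_2|\le1/2$ we have $H\le\frac32-2\log3<0$, so the orbit avoids this disc.

Where $\chi=1$, $H$ is the real part of a locally holomorphic function of $\zeta=\xi_1+i\xi_2$, with derivative $-i\big(1-4/(1+\zeta^2)\big)$. For large $|\xi|$,
$$|\nabla^m(\chi\phi)|\lesssim|\xi|^{-1-m}.$$
So the only critical points are the nondegenerate saddles $(\pm\sqrt3,0)$, both on $H=0$. The orbit is therefore a regular level curve joining the two ends of the line $\xi_2=\eta$.

Outside a fixed large square, orbits are graphs $\xi_2=\mathsf y(\xi_1,\eta)$, with time element $\partial_\eta\mathsf y\,|d\xi_1|$. Implicit differentiation gives
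$$|\partial_\eta^m(\mathsf y-\eta)|\lesssim(|\xi_1|+\eta)^{-1-m}.$$
These parts of the orbit satisfy (4.1) and contribute $O(\langle\eta\rangle^{-3})$ to $D''$. For large $\eta$ they make up the whole orbit.

For bounded $\eta$, consider the remaining part, between two fixed vertical lines. It is independent of $L$. Its transit time is smooth up to $\eta=0$, except for the passages near the saddles. In Morse coordinates $H=xy$, a saddle passage takes time
$$\mathsf t(\eta)=\int_{\eta/a}^aw(x,\eta/x)\,\frac{dx}x,$$
where $a>0$ is fixed and $w>0$ is the smooth area density. Write
$$w=w(0,0)+xw_1(x)+yw_2(y)+xyw_3(x,y).$$
The first term contributes $w(0,0)\log(a^2/\eta)$. The next two contribute smooth functions. The last contributes $\eta\,\mathsf t_3(\eta)$, where $\mathsf t_3'=O(\eta^{-1})$ and $\mathsf t_3''=O(\eta^{-2})$. Thus, as $\eta\to0$,
$$\mathsf t=O(\log(1/\eta)),\qquad\mathsf t''=w(0,0)\eta^{-2}+O(\eta^{-1}).$$
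Both claims follow. ∎

In the frame of the fluid, a pair passing along the *track* $\xi_2=y'$ therefore produces the shear
$$(\xi_1,\xi_2)\mapsto\big(\xi_1+D(\xi_2-y'),\ \xi_2\big).$$

### 4.2. Many tracks

We cannot control the phases of the pairs on their circles. The next lemma holds for all phases.

**Lemma 5.** *For $i=1,\dots,M$, let $(y_{i,l})_l$ decrease from above $5L$ to below $-5L$, with*
$$y_{i,l}-y_{i,l+1}=\beta_i+O(M^2/L),\qquad\beta_i=\beta(1+iM^{-3}),\qquad\beta\asymp M/s.\tag{4.3}$$
*Let $\mathcal T$ list the terms lying in $[-5L,5L]$, with multiplicity, and put*
$$\lambda(y)=\sum_{y'\in\mathcal T}D'(y-y').$$
*Outside a subset of $\mathcal I=[-M^6,M^6]$ of relative measure $O(k^{-8})$,*
$$\operatorname{dist}(y,\mathcal T)\ge1/M\qquad\text{and}\qquad|\lambda(y)|\ge k^8.\tag{4.4}$$

*Proof.* Use normalized Lebesgue measure on $\mathcal I$, and recall that $k^8=s^{1/4}$. There are $O(s|\mathcal I|)$ tracks within distance $1$ of $\mathcal I$. So the first condition fails with probability $O(s/M)$.

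Put $\delta=s^{-3/4}$. We first show that
$$\mathbb P\big(\operatorname{dist}(y,\mathcal T)>\delta\big)\lesssim s^{-1/4}.\tag{4.5}$$
On $2\mathcal I$, the $i$th sequence agrees with an arithmetic progression of step $\beta_i$, up to an error $O(M^8/L)\le\delta/2$. Let $\mathbf 1_i$ be the indicator of the $\delta/2$-neighborhood of this progression. Then
$$\mathbb E\mathbf 1_i=\frac\delta{\beta_i}\big(1+O(1/M)\big).$$

For $i\ne i'$, reduce any translate of the $i$th progression modulo $\beta_{i'}$. It moves in steps of size $|\beta_i-\beta_{i'}|\in[\beta M^{-3},\beta M^{-2}]$. Across $\mathcal I$ it makes $\gtrsim M$ complete circuits. In each circuit, it visits a given interval of length $\delta$ a total of $\delta/|\beta_i-\beta_{i'}|+O(1)\gtrsim M$ times. Averaging over the translates by $[-\delta/2,\delta/2]$ gives
$$\mathbb E(\mathbf 1_i\mathbf 1_{i'})=\frac{\delta^2}{\beta_i\beta_{i'}}\big(1+O(1/M)\big).$$
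Thus $\sum_i\mathbf 1_i$ has mean $\asymp s^{1/4}$ and variance $O(s^{1/4})$. Chebyshev's inequality proves (4.5).

The function $\mathcal N(y)=\sum_{y'\in\mathcal T}\langle y-y'\rangle^{-2}$ has mean $O(s)$. So it exceeds $s^{5/4}$ with probability $O(s^{-1/4})$. It varies by a bounded factor on unit intervals. Hence, outside a set of probability $O(s^{-1/4})$, the point $y$ lies in the $\delta$-neighborhood of a track, throughout which $\mathcal N\lesssim s^{5/4}$.

The union of these neighborhoods, with $\mathcal T$ removed, has $O(s|\mathcal I|)$ components. On each component, (4.2) gives
$$\lambda'\ge c\delta^{-2}-O(s^{5/4})\gtrsim s^{3/2}.$$
So $\{|\lambda|<s^{1/4}\}$ meets each component in length $O(s^{-5/4})$. These sets have total probability $O(s^{-1/4})$. ∎

### 4.3. Material coordinates

Fix $T\in(0,T_0]$ and a continuous path $W$ with
$$W(0)=0,\qquad\sup_{[0,T]}|W|\le\nu^{1/3}.\tag{4.6}$$
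All estimates through the end of Section 5 are uniform in $W$. The maps $\Phi_t-o(t)-W(t)$ form the flow of
$$b(x,t)=v(x+o(t)+W(t),t)-o'(t).$$
From now on, $z$ and $X_\pm$ denote positions relative to $o$, and $\psi_f$ denotes $\psi_f(\cdot+o+W)$. Since $|W|\le r$, (3.7) still holds on $B_{2R}$ at distance at least $d/10$ from $X_\pm$.

Define
$$\chi_n(x)=\chi\Big(\frac{|x|-R_n}{2h_n}\Big),\qquad w_n=\nabla^\perp\Big(\chi_n\sum_{f\text{ in stage }n}\psi_f\Big),\qquad\bar b=b-\sum_nw_n .$$
The $w_n$ are supported in disjoint annuli. By (3.7) and (3.9),
$$\|\bar b-Sx\|_{C^3(B_{2R})}\lesssim T_0+k_1^{-1}.\tag{4.7}$$
For each $j\le J$ and $x\in B_{2R}$, we also have
$$|\bar b(x,t)-\bar b(x,t')|\lesssim k_j|t-t'|+d_j^{1/2}.\tag{4.8}$$
Indeed, the epochs $j'\ge j$ and the shift $W$ contribute $O(d_j^{1/2})$. Apply (3.8), with cut-off kernels, to the remaining terms. The background has Lipschitz constant $O(1)$ in time. The earlier epochs, if any, have total Lipschitz constant $O(r_{j-1}^{-2})\le k_j$.

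Let $Y_t$ be the flow of $\bar b$, and let
$$\mathcal S=\{||x|-R|<R/10,\ \pi/12<\arg x<\pi/6\}.$$
For small $T_0$, trajectories starting within $R/100$ of $\mathcal S$ remain in
$$\{R/2<|x|<3R/2,\ \pi/16<\arg x<3\pi/16\}.$$
There $Y_t$ and its inverse are bounded in $C^2$. In this sector $x\cdot Sx\le-c$ and $\det(x,Sx)\ge c$. So $|Y_t(a)|$ decreases at a rate $\asymp1$. Let $t_n(a)$ be the time at which it equals $R_n$.

The vector $\mathsf p(a,t)=\nabla Y_t(a)^{\mathsf T}Y_t(a)$ satisfies
$$\det(\mathsf p,\partial_t\mathsf p)=\det\big(Y,\ (\nabla\bar b)^{\mathsf T}Y+\bar b\big)=2\det(Y,SY)+O(T_0+k_1^{-1})\asymp1.$$
Thus its direction turns at a rate $\asymp1$. Let $p_n(a)$ be the unit vector along $\mathsf p(a,t_n(a))$. The $p_n$ are uniformly Lipschitz, and $t_{n+1}-t_n\asymp\ell_n$. Consequently,
$$|p_{n+1}(a')\cdot p_n(a)^\perp|\gtrsim\ell_n\qquad\text{if }|a-a'|\lesssim h_n.\tag{4.9}$$

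Let $Y^n_t$ be the flow of $\bar b+w_n$, and define the area-preserving diffeomorphism
$$\Psi_n=Y_T^{-1}\circ Y^n_T .$$
Put
$$\mathcal A_n=\{a\in\mathcal S:R_n+6h_n<|a|<R+c_0T\}.$$
Here $c_0$ is so small that the trajectories $Y_t(a)$ from $\mathcal A_n$ reach radius $R$ by time $T/2$.

**Proposition 6.** *There is $\mathcal G_n\subset\mathcal A_n$ with $|\mathcal A_n\setminus\mathcal G_n|\lesssim k^{-8}$, such that every $a$ within distance $d^2$ of $\mathcal G_n$ has the following properties.*

1. *There are times $t_-<t_+$ such that $Y^n_t(a)=Y_t(a)$ before $t_-$, and $Y^n_t(a)=Y_t(\Psi_n(a))$ after $t_+$. In between, $\big||Y^n_t(a)|-R_n\big|\le6h$. Also $|\Psi_n(a)-a|\lesssim h$.*
2. *$\nabla\Psi_n(a)=\lambda_n\,p_n(a)^\perp\otimes p_n(a)+O(1)$ for a number $\lambda_n=\lambda_n(a)$ with $|\lambda_n|\gtrsim k^8$.*
3. *$|\nabla\Psi_n(a)|+|\nabla^2\Psi_n(a)|\le d^{-2}$.*

*Proof.* Write $z_i,\psi_i$ for the pairs of this stage, and put $V=\Gamma/d\asymp V_i$. Split $\bar b+w_n=b^{\rm near}+b^{\rm far}$, where
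$$b^{\rm near}=\sum_i\nabla^\perp\Big(\chi\Big(\frac{|x-z_i|}{Ld}\Big)\psi_i\Big).$$
By (3.7),
$$|\nabla^m(b^{\rm far}-\bar b)|\lesssim\sum_i\frac{\Gamma d}{(Ld+|x-z_i|)^{m+2}}+d^{1/2}\qquad(m\le2).\tag{4.10}$$
At most one $z_i$ is within $g/3$ of a given point. So $|b^{\rm far}|\lesssim V/L^2=hV$.

**Step 1: a reference trajectory.** Fix $\bar a\in\mathcal A_n$. Define $t_-$ by $|Y_{t_-}(\bar a)|=R_n+5h$. Let $\alpha\asymp1$ be the inward radial speed of this trajectory at $t_-$, and put $t_+=t_-+10h/\alpha$. On $[t_-,t_+]$, let $x_*$ be the trajectory of $b^{\rm far}$ starting at $Y_{t_-}(\bar a)$.

Outside the annulus $b^{\rm far}=\bar b$, so $|x_*|=R_n+O(h)$. By (3.4), the polar angle of $z_i$ relative to $x_*$ increases at the rate $(V_i/R_n)(1+O(h))$. During one relative revolution, the $i$th term of (4.10) with $m=0$ has time integral $O(d/L)$ along $x_*$. Hence
$$\int_t^{t'}|b^{\rm far}-\bar b|(x_*)\lesssim\frac ML\,(t'-t+d).$$
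In particular, $|x_*(t')-x_*(t)|\lesssim t'-t+d$. With (4.8), this gives
$$|x_*(t')|-|x_*(t)|=-\alpha(t'-t)+O\Big(\frac ML(t'-t+d)\Big).\tag{4.11}$$

Let $t_{i,l}$ be the successive times at which $z_i$ and $x_*$ have the same polar angle. Set
$$y_{i,l}=\frac{|x_*(t_{i,l})|-|z_i(t_{i,l})|}d .$$
Consecutive times differ by $(2\pi R_n/V_i)(1+O(h))\lesssim Md$. The corresponding angles differ by $O(Md)$, so (3.5) applies. Together with (4.11), it gives (4.3) with
$$\beta=8\pi^2\alpha R_n/\Gamma .$$
The sequences run from above $5L$ to below $-5L$, since $h/d\gg L$.

During the revolution centered at $t_{i,l}$, the radial difference $|x_*|-|z_i|$ changes at a rate $O(hV)$. Therefore
$$|x_*-z_i|\gtrsim d|y_{i,l}|+V|t-t_{i,l}|.$$
Near the endpoints $t_\pm$, the distance is $\gtrsim h$. Now (4.10) yields
$$\int_{t_-}^{t_+}\sup_{|x-x_*|\le Ld}\big(|\nabla b^{\rm far}|+d|\nabla^2b^{\rm far}|\big)\,dt\lesssim h+\sum_{i,l}(L+|y_{i,l}|)^{-2}\lesssim\frac ML.\tag{4.12}$$

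**Step 2: comparison with straight tracks.** Let $\mathsf O$ be the rotation taking $e_2$ to $-x_*(t_-)/|x_*(t_-)|$. Use the coordinates
$$x=x_*(t)+d\,\mathsf O\xi,\qquad|\xi|\le L .$$
For $|y_{i,l}|\le5L$, call the interval $|t-t_{i,l}|\le5Ld/V_i$ a *pass*. The passes are disjoint, and outside them $b^{\rm near}$ vanishes on $|\xi|\le L$.

During a pass, put
$$\zeta(t)=\big(V_i(t-t_{i,l})/d,\ y_{i,l}\big).$$
The radial direction varies by $O(h)$, and $|x_*'|\lesssim hV$. So in the $\xi$ coordinates, the pair has midpoint $\zeta+O(hL)=\zeta+O(1/L)$ and half-separation $e_2+O(h)$. By (3.7), its near field is
$$\frac{V_i}d\Big(P(\xi-\zeta)+O\big(L^{-1}\langle\xi-\zeta\rangle^{-3}\big)\Big)\tag{4.13}$$
at distance at least $1/4$ from $\zeta\pm e_2$. The first two derivatives of the error obey the same bound. Here the error in the half-separation contributes $O(h\langle\xi-\zeta\rangle^{-2})$ on $|\xi-\zeta|\le3L$. The net circulation and the remainder in (3.7) contribute $O(d\log(1/d))$ on the same set.

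Trajectories of $\bar b+w_n$ thus solve $\xi'=\mathcal P+E$. The model field $\mathcal P$ equals $(V_i/d)P(\xi-\zeta)$ during each pass and vanishes between passes. The error $E$ consists of the error in (4.13) and the rescaled difference $b^{\rm far}(x)-b^{\rm far}(x_*)$.

Let $\xi^0$ be a trajectory of $\mathcal P$ starting in $\mathcal I^2$, whose initial second coordinate $y$ satisfies (4.4). By (4.1), it travels a distance $O(M\log L)$, so $|\xi^0|\lesssim M^6$. Take suprema over the tube $|\xi-\xi^0(t)|\le1/4$. Then (4.1), (4.12) and (4.13) give
$$\int\sup(|E|+|\nabla E|)\,dt\lesssim\frac{M^7}L,\qquad\int\sup(|\nabla^2\mathcal P|+|\nabla^2E|)\,dt\lesssim M^2.\tag{4.14}$$

The linearized model flow along $\xi^0$, between any two times, has norm $O(M^C)$. On any part of a single pass, this follows from Gronwall's inequality, (4.1), and $|\eta|\ge1/M$, where $\eta=y-y_{i,l}$. The same argument gives $|D'(\eta)|\lesssim M^C$, and $|D'(\eta)|\lesssim\eta^{-2}$ for $|\eta|\ge1$. Complete passes compose to a single shear, whose coefficient is at most $\sum|D'(y-y_{i,l})|\lesssim M^C$.

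Now let $\xi$ be a true trajectory starting within $1/L$ of $\xi^0(t_-)$. As long as it stays in the tube, Duhamel's formula and (4.14) give
$$\sup|\xi-\xi^0|\lesssim M^C\big(L^{-1}+\sup|\xi-\xi^0|^2\big).$$
By continuity, $\sup|\xi-\xi^0|\lesssim M^C/L$ throughout.

The coefficient matrices of the two linearized equations therefore differ by $O(M^C/L)$ in $L^1_t$. By Duhamel's formula again, their propagators differ by $O(M^C/L)$. The second variation equation then bounds the second derivatives of the true flow by $O(M^C)$. In particular, the true flow from $t_-$ to $t_+$ has derivative
$$\mathrm{Id}+\lambda(y)\,e_1\otimes e_2+O(M^C/L),\qquad k^8\le|\lambda(y)|\lesssim M^C.\tag{4.15}$$

**Step 3: return to material coordinates.** These trajectories stay within $O(M^6d)\ll h$ of $x_*$. By (4.11), they are outside the annulus supporting $w_n$ at $t_-$, and have crossed it by $t_+$. Trajectories of $\bar b$ move inward, so there is no other visit. Thus
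$$\Psi_n=Y_{t_+}^{-1}\circ(\text{true flow from }t_-\text{ to }t_+)\circ Y_{t_-}.$$
Properties 1 and 3 follow.

Let $\mathsf F=\nabla Y_{t_n(a)}(a)$. The derivatives of the two outer factors are $\mathsf F^{-1}+O(h)$ and $\mathsf F+O(h)$. The vector $\mathsf F^{\mathsf T}\mathsf Oe_2$ is parallel to $p_n(a)$ up to $O(h)$, and $\mathsf F^{-1}\mathsf Oe_1$ is perpendicular to it. Since $hM^C\le1$, (4.15) gives property 2.

Finally, the preimage of the square $\mathcal I^2$ at time $t_-$ contains a disc about $\bar a$ of radius $\asymp M^6d$. By Lemma 5, all but a fraction $O(k^{-8})$ of this disc corresponds to values of $y$ satisfying (4.4). The $d^2$-neighborhood of each such point is covered by Step 2. Cover $\mathcal A_n$ by these discs with bounded overlap to obtain $\mathcal G_n$. ∎

## 5. A contracted vector field with bounded divergence

Large derivatives of the flow do not by themselves imply dissipation. We use the following stronger property.

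**Proposition 7.** *Let $T\in(0,T_0]$, $a_*\in\mathcal C$, $e=a_*/R$ and $\varepsilon>0$. There are a disc $B\subset\{|a-a_*|<\varepsilon\}$ and a constant $C_*$ with the following property. For all small $\nu$ and every $W$ satisfying (4.6), there is a Lipschitz field $Z=\kappa\,(e^\perp-me)$ on $B$ such that*
$$0\le\kappa\le1,\qquad|\{\kappa<1\}|\le\varepsilon|B|,\qquad|m|\le\varepsilon\ \text{ on }\{\kappa>0\},$$
$$|\operatorname{div}Z|\le C_*,\qquad(\nabla\Phi_T)Z\ \text{ is uniformly negligible}.$$

*Proof.* Choose a large epoch $j_*$, independently of $\nu$. Let $n_*$ be its first stage, and let $\ell_*=\ell_{n_*-1}$. Take $B$ with center $(R_{n_*}+\ell_*/2)e$ and radius $\ell_*/6$. It lies in the gap just outside stage $n_*$.

Relabel the stages from $n_*$ through the end of epoch $J$ as $1,\dots,\bar n$. Since $\bar n\ge k_J^2$ and $\log(1/\nu)\le4\log(1/r_{J+1})\lesssim k_J$,
$$2^{-\bar n}\text{ is negligible}.\tag{5.1}$$
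Similarly, a stage $n$ in an epoch $j>j_*$ has $n\ge k_{j-1}^2$ and $\log(1/d_n)\lesssim k_{j-1}$. So for some $q_0\ge1$ depending on $j_*$,
$$d_n^{-2}\le q_n:=q_0(1.1)^n.\tag{5.2}$$

**The good set.** Put $a_0=a$ and $a_n=\Psi_n(a_{n-1})$. Define
$$\kappa(a)=\prod_{n=1}^{\bar n}\Big(1-2d_n^{-2}\operatorname{dist}(a_{n-1},\mathcal G_n)\Big)_+ .$$
As long as the preceding factors are positive, the total displacement is $O(\sum h_n)\ll\ell_*$, so $a_{n-1}\in\mathcal A_n$. Consider the first $n$ with $a_{n-1}\notin\mathcal G_n$, and use area preservation. This gives
$$|\{\kappa<1\}|\lesssim\sum_{j\ge j_*}k_j^2k_j^{-8}.$$
Since $|B|\asymp k_{j_*-1}^{-6}$, this is at most $\varepsilon|B|$ for large $j_*$.

On the open set $\{\kappa>0\}$, property 1 of Proposition 6 shows by induction that the trajectory crosses the annuli one after another. Hence
$$\Phi_T=Y_T\circ\Psi_{\bar n}\circ\dots\circ\Psi_1+o(T)+W(T).\tag{5.3}$$
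We work on this set from now on. Write $\mathsf B_n=\nabla\Psi_n(a_{n-1})$ and $\mathsf A_n=\mathsf B_n\cdots\mathsf B_1$, with $\mathsf A_0=\mathrm{Id}$.

**Cones.** For a small fixed $c>0$, let
$$\mathcal K_n=\{\xi:|p_n(a_{n-1})\cdot\xi|\ge c\ell_n|\xi|\}.$$
If $\xi\in\mathcal K_n$, property 2 gives $|\mathsf B_n\xi|\gtrsim k^5|\xi|$. It also shows that $\mathsf B_n\xi$ makes an angle $O(k^{-5})\ll\ell_n$ with the line through $p_n^\perp$. By (4.9), and since $\ell_{n+1}\le\ell_n$, we get $\mathsf B_n\xi\in\mathcal K_{n+1}$.

On $B$ we have $p_1=e+O(\ell_*)$, so $e\in\mathcal K_1$. Thus $\xi_n=\mathsf A_ne$ satisfies
$$|\xi_n|\ge2|\xi_{n-1}|.$$

Define
$$m_n=\frac{\xi_n\cdot\mathsf A_ne^\perp}{|\xi_n|^2},\qquad Z_n=e^\perp-m_ne .$$
Since $\det\mathsf A_n=1$,
$$\mathsf A_nZ_n=\frac{\xi_n^\perp}{|\xi_n|^2}.\tag{5.4}$$
The vector $Z_{\bar n}$ is contracted, so it is not in $\mathcal K_1$. Hence $|m_{\bar n}|\lesssim\ell_*$, which is at most $\varepsilon$ for large $j_*$. Set $m=m_{\bar n}$ and $Z=\kappa Z_{\bar n}$. By (5.1), (5.3) and (5.4), $(\nabla\Phi_T)Z$ is negligible.

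**The divergence.** In the rest of this proof, constants may depend on $q_0$. By (5.4),
$$m_n-m_{n-1}=\frac{\xi_n\cdot\mathsf B_n\xi_{n-1}^\perp}{|\xi_n|^2|\xi_{n-1}|^2}.\tag{5.5}$$
Using property 3 and (5.2), we obtain, for $l\le n$,
$$|m_n-m_l|\lesssim q_l|\xi_l|^{-2}.\tag{5.6}$$

The matrix $\mathsf A_n\mathsf A_l^{-1}$ maps the orthonormal basis $\xi_l/|\xi_l|,\ \xi_l^\perp/|\xi_l|$ to
$$\frac{\xi_n}{|\xi_l|},\qquad|\xi_l|\big(\mathsf A_nZ_n+(m_n-m_l)\xi_n\big).$$
So its norm is $O(q_l|\xi_n|/|\xi_l|)$. In particular $|\mathsf A_n|\lesssim|\xi_n|$, and therefore $|\nabla_a\mathsf B_l|\lesssim q_l|\xi_{l-1}|$. The product rule gives
$$|\nabla_a\xi_n|\lesssim\sum_{l\le n}q_l^2\,\frac{|\xi_n|}{|\xi_l|}\,|\xi_{l-1}|^2\lesssim q_n^2|\xi_n||\xi_{n-1}|.$$
Differentiating (5.5), we find
$$|\nabla_a(m_n-m_{n-1})|\lesssim\frac{q_n^3}{|\xi_n|}\le q_n^32^{-n}.$$
This is summable, because $1.1^3<2$. Thus $|\operatorname{div}Z_{\bar n}|\lesssim1$.

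Finally, (5.4) and (5.6) give $|\mathsf A_lZ_{\bar n}|\lesssim q_l2^{-l}$. Therefore, almost everywhere,
$$|Z_{\bar n}\cdot\nabla\kappa|\le\sum_n2q_n|\mathsf A_{n-1}Z_{\bar n}|\lesssim\sum_nq_n^22^{-n}\lesssim1 .$$
This bounds $\operatorname{div}Z$ independently of $\nu$ and $W$. ∎

## 6. Proof of Theorem 1

### Families satisfying (H)

It suffices to treat $T\le T_0$. Let $\theta$ solve (1.3) with smooth datum $\theta_0$. The stochastic representation gives
$$\mathbb E\int\theta_0\,(F\circ\Phi_T)=\int\theta(T)\,F$$
for every smooth deterministic $F$. Take $F=\theta(T)$, and use area preservation and the energy equality:
$$\mathbb E\int\theta_0\,\big(\theta(T)\circ\Phi_T\big)=\|\theta(T)\|_2^2,\tag{6.1}$$
$$\mathbb E\,\|\theta_0-\theta(T)\circ\Phi_T\|_2^2=2\nu\int_0^T\|\nabla\theta\|_2^2\,dt.\tag{6.2}$$

The event (4.6) has probability tending to one. On this event, for any fixed $\varphi\in C_c^\infty(B)$,
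$$\int\operatorname{div}(\varphi Z)\,\big(\theta(T)\circ\Phi_T\big)=-\int\varphi\,\nabla\theta(T,\Phi_T)\cdot(\nabla\Phi_T)Z\longrightarrow0.\tag{6.3}$$
The convergence is uniform in $W$, by Proposition 7 and Lemma 2.

*Positive dissipation.* Suppose $\theta_0$ is not constant on $\mathcal C$. Choose $a_*\in\mathcal C$ with $e^\perp\cdot\nabla\theta_0(a_*)\ne0$. Apply Proposition 7 with $\varepsilon$ small. Take $0\le\varphi\le1$ with $\int\varphi^2\ge|B|/2$. Then
$$\Big|\int\operatorname{div}(\varphi Z)\,\theta_0\Big|=\Big|\int\varphi\,Z\cdot\nabla\theta_0\Big|\ge c>0,$$
while $\|\operatorname{div}(\varphi Z)\|_2$ is bounded. Both bounds are uniform in $\nu$ and $W$. By (6.3), $\|\theta_0-\theta(T)\circ\Phi_T\|_2$ is bounded below on the event (4.6). Now (6.2) gives (1.2).

*Almost total dissipation.* For given $\varepsilon$, take $B$ and $\varphi$ as above, and let
$$\theta_0=\varphi\cos(\Lambda e^\perp\cdot x),$$
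where $\Lambda$ is large but independent of $\nu$. Then $\|\theta_0\|_2^2\ge|B|/5$ and $|\theta|\le1$. Since $Z\cdot e^\perp=\kappa$,
$$\operatorname{div}\big(\Lambda^{-1}\varphi\sin(\Lambda e^\perp\cdot x)\,Z\big)=\kappa\theta_0+O_{\varphi,C_*}(\Lambda^{-1}).$$
Apply (6.3) with this test function, and then use (6.1). For large $\Lambda$,
$$\limsup_{\nu\to0}\|\theta(T)\|_2^2\le2\varepsilon|B|\le10\varepsilon\|\theta_0\|_2^2 .$$
The equation for $\theta$ is linear and does not affect $v$. Multiplying $\theta_0$ by a large constant, we obtain
$$\limsup_{\nu\to0}\|u^\nu(T)\|_2^2\le11\varepsilon\|u_0\|_2^2 .$$

The data $v_0^\nu=v_0^{J(\nu)}$ satisfy (H) for all small $\nu$, and converge to $v_0$ in $H^\sigma$. This proves (c).

### The fixed datum

Set
$$\mathcal V=\bigcup_{J\ge1}\big[\,k_{J+1}^{-1/J},\ r_J^4\,\big].$$
In the variable $\log\log(1/\nu)$, the gap after the $J$th interval has length $\log(8A^4J)$ and ends at $\log k_J+O(1)$. So $\mathcal V$ has asymptotic density one.

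Let $\nu$ lie in the $J$th interval, so that $J(\nu)=J$. Let $v^\nu$ and $\tilde v$ be the planar solutions with data $v_0$ and $v_0^J$. By (2.2), these data differ by $O(\nu^J)$ in $L^2$.

Put $t_*=\nu^{\sqrt J}$, which is negligible. By Lemma 2, $\tilde v(t_*)-v_0^J$ is negligible in every $H^m$. Also $\int_0^{t_*}\|\nabla\tilde v\|_\infty\,dt\le1$, so the $L^2$ stability estimate gives
$$\|v^\nu(t_*)-\tilde v(t_*)\|_2\lesssim\nu^J .$$
By Lemma 2, the $H^{2m}$ norm of this difference is at most $\nu^{-O_m(\sqrt J)}$. By interpolation, its $H^m$ norm is negligible. Thus the family $v^\nu(t_*+\cdot)$, $\nu\in\mathcal V$, satisfies (H).

Testing (1.3) against $\theta_0$ gives
$$\|\theta^\nu(t_*)-\theta_0\|_2^2\le2\int\theta_0\,\big(\theta_0-\theta^\nu(t_*)\big)\lesssim_{\theta_0}t_* .$$
The evolution (1.3) is an $L^2$ contraction. So restarting the scalar from $\theta_0$ at time $t_*$ changes it by $o(1)$ in $L^2$ at all later times. The results for families satisfying (H), applied on an interval of length $\min(T/2,T_0)$, now prove (a) and (b).

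### The Euler limit

The equations bound $\partial_tu^\nu$ in a fixed negative Sobolev space. So a subsequence converges in $C([0,T_0];L^2_{\rm weak})$ to some $u=(v,\theta)$.

By Proposition 3, $v^\nu$ is bounded in $H^\sigma$ on $[t_*,T_0]$. The Aubin–Lions lemma and the energy bound give $v^\nu\to v$ strongly in $L^2([0,T_0]\times\mathbb T^2)$. The only nonlinear terms are $v^\nu\otimes v^\nu$ and $v^\nu\theta^\nu$, and both pass to the limit. Hence $u$ is a weak solution of the unforced Euler equations with datum $u_0$.

Finally, for each $t\in(0,T_0]$, weak lower semicontinuity and (a) give
$$\|u(t)\|_2^2\le\|u_0\|_2^2-2\liminf_{\mathcal V\ni\nu\to0}\nu\int_0^t\|\nabla u^\nu\|_2^2\,dt'<\|u_0\|_2^2 .$$
This proves (d) and completes the proof of Theorem 1. ∎
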